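\documentclass[12pt]{amsart}
\usepackage{times,fullpage}
\usepackage{latexsym,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Qbar}{\overline{\Q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}

\title{Simple connectivity and Galois conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that simple connectivity of smooth complex projective varieties is not an algebraic property. For every
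automorphism $\sigma$ of $\Qbar$ other than the identity and complex conjugation, there is a simply connected smooth
projective surface whose conjugate by $\sigma$ has infinite fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about K\"ahler groups is how much of the fundamental group of a smooth projective variety $X$ is
determined by algebra. Applying a field automorphism $\sigma$ to the equations of $X$ produces a conjugate variety
$X^\sigma$. Since finite coverings are algebraic, $\pi_1(X)$ and $\pi_1(X^\sigma)$ have the same finite quotients. In 1964
Serre~\cite{Se} showed that the groups themselves can differ, and many more examples are now known; see for
instance~\cite{BCG,St}. Two later results form the background to this paper.

The first says that Serre's phenomenon occurs for every $\sigma$ for which it possibly can.
\begin{thm}[Gonz\'alez-Diez--Jaikin-Zapirain~\cite{GJ}]\label{t:GJ}
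Let $\Delta$ be a cocompact hyperbolic triangle group. Then $\Gal(\Qbar/\Q)$ acts faithfully on the set of isomorphism classes
of curves $N\backslash\Hyp^2$, where $N\subset\Delta$ is a torsion-free normal subgroup of finite index. Moreover, for every
$\sigma$ other than the identity and complex conjugation there is a smooth projective surface $S$ with
$\pi_1(S)\not\cong\pi_1(S^\sigma)$.
\end{thm}
The second concerns the part of the fundamental group that finite coverings do not see. Toledo~\cite{Tol} found the first
projective varieties for which this part is nontrivial, and it has recently turned out that it can be everything.
\begin{thm}[Hu--Wu~\cite{HW}]\label{t:HW}
There are smooth projective surfaces whose fundamental group is infinite and has no nontrivial finite quotient.
\end{thm}

These statements leave open whether the triviality of $\pi_1(X)$ is invariant under conjugation. For curves it is, because
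their fundamental groups are residually finite. For the same reason, finite coverings detect whether a closed three-manifold
is simply connected. In his comparison of three-manifold groups with K\"ahler groups, Kotschick~\cite{Kot} points out that
complex surfaces occupy a borderline position similar to that of three-manifolds. For the present question they turn out to
behave as badly as possible. We shall prove:
\begin{thm}\label{t:main}
Let $\sigma\in\Gal(\Qbar/\Q)$ be different from the identity and from complex conjugation. Then there is a smooth projective
surface $S$ over $\Qbar$ such that $S(\C)$ is simply connected, whereas the fundamental group of $S^\sigma(\C)$ is infinite,
and in fact contains a nonabelian free group.
\end{thm}
To our knowledge, no simply connected variety with a non-simply connected conjugate was previously known.
Theorem~\ref{t:main} strengthens the second statement of Theorem~\ref{t:GJ}. It also implies Theorem~\ref{t:HW}, which is not
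used in the proof. The first statement of Theorem~\ref{t:GJ} is used only to cover all $\sigma$ at once, and is not needed if
$\sigma(\sqrt5)=-\sqrt5$.

The strategy is the following: {\it a closed polygon of complex geodesics in the ball can be opened up by Galois conjugation.
This produces an element of order three that is trivial for one variety and nontrivial for its conjugate. One then builds a space
of configurations of points whose whole fundamental group collapses when this one element is trivial.}

To state the two halves of the argument, let $L$ be a line bundle on a connected manifold $Y$, and $L^\times$ the complement
of its zero section. Let $z\in\pi_1(L^\times)$ be the class of the positive loop in a fibre, and put
$$
\pi(Y,L)=\pi_1(L^\times)/\langle z^3\rangle \ .
$$
This is a central extension of $\pi_1(Y)$ by $\langle z\rangle$. We say that $z$ {\it survives} if it is nontrivial in
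$\pi(Y,L)$, and that it {\it dies} otherwise. By the homotopy sequence of $L^\times\to Y$, it survives if and only if
$c_1(L)$ vanishes modulo $3$ on $\pi_2(Y)$.

\begin{thm}\label{t:z}
Let $\sigma$ be an automorphism of $\C$ whose restriction to $\Qbar$ is neither the identity nor complex conjugation. Then there
are a smooth projective surface $Y$ with $b_1(Y)=0$ and a line bundle $L$ on $Y$ such that $z$ dies for $(Y,L)$ and survives for
$(Y^\sigma,L^\sigma)$. Moreover, $\pi_1(Y^\sigma)$ contains a nonabelian free group.
\end{thm}

\begin{thm}\label{t:amp}
Let $\sigma$ be an automorphism of $\C$, and let $L$ be a line bundle on a smooth projective surface $Y$ with $b_1(Y)=0$. Assume
that $z$ dies for $(Y,L)$ and survives for $(Y^\sigma,L^\sigma)$. Then there is a smooth projective surface $S$ such that
$\pi_1(S)$ is finite, and some subgroup of $\pi_1(S^\sigma)$ surjects onto $\pi_1(Y^\sigma)$.
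\end{thm}

Several ingredients have precedents. As recalled in~\cite{HW}, Eyssidieux used orbifold structures along totally geodesic
divisors to produce torsion elements that are invisible in finite quotients. The pentagon in the proof of Theorem~\ref{t:z} is the
one familiar from the work of Drinfeld and Ihara on Galois actions, cf.~\cite{Ih}. In the proof of Theorem~\ref{t:amp} we kill
powers of Dehn twists in a family of curves, in the spirit of Bogomolov and Katzarkov~\cite{BK}. The braid relations we impose are
modelled on the finite unitary quotients of braid groups studied by Assion~\cite{As}. The representation we use is a Burau
representation twisted by a local system, as in the Long--Moody construction~\cite{Lo}; compare also~\cite{CT}.

\section{Proofs}\label{s:proofs}

Until the very end all varieties are over $\C$, and $\sigma$ is an automorphism of $\C$. A map of connected spaces is called
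$2$-connected if it is bijective on $\pi_1$ and surjective on $\pi_2$.

\subsection{Two lemmas of Lefschetz type}

The first lemma is a well-known variant of Serre's construction of varieties with finite fundamental group; compare
\cite[Lemma~6]{HW}. We include the proof because we need it for a variety and its conjugate simultaneously.

\begin{lem}\label{l:orb}
Let $X$ be a smooth projective variety, $D=D_1+\dots+D_r$ a divisor with simple normal crossings, $\mu_i$ a meridian of $D_i$, and
$m_1,\dots,m_r$ positive integers. There is a smooth projective surface $S$ with a morphism $g\colon S\to X$ such that
$$
\pi_1(S)\cong\pi_1(X\setminus D)/\langle\!\langle\mu_1^{m_1},\dots,\mu_r^{m_r}\rangle\!\rangle \ .
$$
For a line bundle $L$ on $X$, the group $\pi_1((g^*L)^\times)$, with its fibre class, is obtained by the same formula from
$L^\times$ and the preimage of $D$. The corresponding statements hold for $g^\sigma\colon S^\sigma\to X^\sigma$.
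\end{lem}
\begin{proof}
The group on the right is the fundamental group of the orbifold, or root stack, $\mathcal X$ with multiplicity $m_i$ along $D_i$.
Let $\mathcal E$ be the direct sum of $\mathcal O$ and the orbifold line bundles $\mathcal O(D_i/m_i)$. Every nontrivial isotropy
element acts on the corresponding fibre of $\mathcal E$ by a non-scalar matrix. Hence the points of $\PP(\mathcal E^{\oplus 3})$
with nontrivial isotropy have codimension at least $3$. Their complement $P^\circ$ is a smooth open subset of the coarse space $P$,
which is projective, and $P^\circ\to\mathcal X$ is $2$-connected.

A general two-dimensional linear section $S$ of $P$ is smooth and contained in $P^\circ$. The inclusion $S\to P^\circ$ is
$2$-connected by the Lefschetz theorem for smooth quasi-projective varieties~\cite[II.1.2]{GM}. Thus $S\to\mathcal X$ is
$2$-connected, and so is its pullback to $L^\times$. The linear subspace has to be taken from a nonempty Zariski open set, and the
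requirement that its conjugate be general for $P^\sigma$ defines another such set. We choose it in the intersection.
\end{proof}

The second lemma will be used to remove the first Betti number. Related statements appear in~\cite{Sh,DPS}.

\begin{lem}\label{l:alb}
Let $f\colon M\to A$ be a morphism from a smooth projective variety of dimension at least $q+3$ to an abelian variety of dimension
$q$. Assume that $f$ is surjective on $\pi_1$ and that its critical locus has codimension at least $q+3$. Then the fibre $F$ over
a regular value is connected, $\pi_1(F)$ maps isomorphically onto $\ker(\pi_1(M)\to\pi_1(A))$, and $\pi_2(F)\to\pi_2(M)$ is
surjective.
\end{lem}
\begin{proof}
All such fibres are isotopic, so it suffices to treat one of them. Let $M'\subset M$ be a general linear section of dimension
$q+2$. It misses the critical locus. By the Lefschetz theorem for $M'\subset M$ and for $F\cap M'\subset F$, it is enough to prove
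the conclusions for $M'$ and a general fibre $F'$ of $f|_{M'}$.

Let $\C^q$ be the universal covering of $A$. For $x\in M'$ and a nonzero linear form $\lambda$ on $\C^q$, the covector
$\lambda\circ df_x$ is nonzero on $T_xM$. By varying $M'$ we can move $T_xM'$ freely in $T_xM$. So, by Sard's theorem, for general
$M'$ the section $(x,\lambda)\mapsto\lambda\circ df_x|_{T_xM'}$ of the pullback of $T^*M'$ is transverse to zero.

Let $\tilde f\colon\tilde M'\to\C^q$ be the pullback of $f|_{M'}$, and consider the proper function
$\psi=|\tilde f-v|^2$ for $v\in\C^q$. Its differential at $x$ is $2\operatorname{Re}(\lambda\circ d\tilde f_x)$, where
$\lambda=\langle\,\cdot\,,\tilde f(x)-v\rangle$. By Sard's theorem again, for almost every $v$ the critical points of $\psi$
outside $F'=\tilde f^{-1}(v)$ are nondegenerate. At such a point $\ker d\tilde f$ has complex dimension at least $3$, and on this
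kernel the Hessian of $\psi$ is the real part of a complex quadratic form. So the Hessian is nonpositive on a real
three-dimensional subspace, and the index is at least $3$. Therefore $\tilde M'$ is obtained from $F'$ by attaching cells of
dimension at least $3$.
\end{proof}

\subsection{Opening a pentagon}

Let $\Delta=\langle x,y\mid x^5,y^5,(xy)^5\rangle$ be the $(5,5,5)$ triangle group. We identify $\Delta\backslash\Hyp^2$ with
$\PP^1$, with branch points $0,1,\infty$, in such a way that $x$ and $y$ are the rotations by $2\pi/5$ about the endpoints $v_0$
and $v_1$ of a lift of the interval $[0,1]$. For a torsion-free normal subgroup $N\subset\Delta$ of finite index, let $a_N$ and
$b_N$ be the images of $v_0$ and $v_1$ in the curve $C_N=N\backslash\Hyp^2$.

\begin{lem}\label{l:far}
If $\sigma$ is as in Theorem~\ref{t:z}, then the hyperbolic distance between $a_N^\sigma$ and $b_N^\sigma$ in $C_N^\sigma$ is
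unbounded as $N$ varies.
\end{lem}
\begin{proof}
Suppose it is always at most $d$. The map $C_N^\sigma\to\PP^1$ is a Galois covering with group $\Delta/N$, branched to order $5$
over $0,1,\infty$. So there is a covering $\Hyp^2\to C_N^\sigma$ over $\PP^1$ that sends $v_0$ to $a_N^\sigma$ and is equivariant
for a surjection $\rho_N\colon\Delta\to\Delta/N$. The classes of $x$ and $y$ in $\Delta/N$ fix $a_N^\sigma$ and $b_N^\sigma$
respectively. They are therefore the images under $\rho_N$ of elements $x',y'\in\Delta$, where $x'$ fixes $v_0$ and $y'$ fixes a
point within distance $d$ of $v_0$.

There are only finitely many such pairs $(x',y')$, so one pair works for all $N$ in a cofinal descending chain. The coverings
$C_N^\sigma$ are then cofinal as well, so that the kernels of the $\rho_N$ intersect trivially. Hence $(x'y')^5=1$, and
$x\mapsto x'$, $y\mapsto y'$ defines an endomorphism $\phi$ of $\Delta$. For $N$ in the chain $\rho_N\circ\phi$ is the canonical
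projection, so $\phi$ is injective. Subgroups of infinite index in $\Delta$ are virtually free, and the Euler characteristic of
$\Delta$ is nonzero. Thus $\phi$ is an automorphism.

It follows that $C_N^\sigma\cong\phi(N)\backslash\Hyp^2$ for $N$ in the chain, and, by passing to quotients, for every $N$. Since
triangle groups are rigid, $\phi$ is induced by an isometry of $\Hyp^2$. Therefore either $C_N^\sigma\cong C_N$ for all $N$, or
$C_N^\sigma$ is the complex conjugate of $C_N$ for all $N$. Both possibilities contradict Theorem~\ref{t:GJ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:z}]
Let $Z$ be the blowup of $\PP^2$ in four rational points in general position. It contains ten $(-1)$-curves, which we call lines.
Hirzebruch~\cite{Hir} showed that the Kummer covering $H\to Z$ with group $(\Z/5)^5$, branched to order $5$ along the ten lines, is
a smooth surface whose universal covering is the ball $\Ball\subset\C^2$. This covering of $Z$ is defined over $\Q$. The preimage
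of the lines in $H$ has simple normal crossings. Its components are fixed curves of commuting automorphisms, so they are totally
geodesic and meet orthogonally.

We give $\Ball$ its Kobayashi metric, which is negatively curved. By the local-to-global principle for quasigeodesics, there is a
$d$ such that no closed geodesic polygon in $\Ball$ has only right angles and only sides longer than $d$. Using Lemma~\ref{l:far},
fix $N$ so that $a_N^\sigma$ and $b_N^\sigma$ have distance greater than $d$.

The lines cut $Z(\R)$ into twelve pentagons. Let $\Omega$ be one of them, with consecutive sides on the lines
$\ell_1,\dots,\ell_5$, indexed modulo $5$. For each $i$ there is a conic bundle $f_i\colon Z\to\PP^1$ that has $\ell_i$ as a
section and whose singular fibres are three pairs of lines. We normalise it so that these fibres lie over $0,1,\infty$ and the
$i$th side of $\Omega$ is mapped onto $[0,1]$. Now choose a connected finite unramified covering $X\to H$ such that
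\begin{itemize}
\item[(a)] each $f_i$ lifts to a morphism $g_i\colon X\to C_N$, and
\item[(b)] $X^\sigma$ has no closed geodesic of length at most $d$.
\end{itemize}
We can achieve (a) because on $H$ the fibres of $f_i$ over $0,1,\infty$ have multiplicity $5$, so that the normalised pullback of
$C_N$ is unramified over $H$. We can achieve (b) because $\pi_1(H)$ is residually finite and $\sigma$ permutes the finite coverings
of $H$. Both conditions persist in further coverings.

The interior of $\Omega$ lifts to $X$, and the lift extends continuously to the boundary. We denote the lifted pentagon by $\Omega$
again. Let $D_i\subset X$ be the component of the preimage of $\ell_i$ containing its $i$th side, put $D=D_1+\dots+D_5$, and let
$P_i\in D_i\cap D_{i+1}$ be the vertices of $\Omega$. After composing $g_i$ with a deck transformation of $C_N\to\PP^1$, we have
$g_i(\{P_{i-1},P_i\})=\{a_N,b_N\}$. Holomorphic maps do not increase the Kobayashi distance. Applying this to $g_i^\sigma$ gives
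\begin{equation}\label{e:far}
\operatorname{dist}_{X^\sigma}(P_{i-1}^\sigma,P_i^\sigma)>d \ .
\end{equation}

Blow up each $P_i$, and then blow up the point where the exceptional curve meets the strict transform of $D_{i+1}$. Call the second
exceptional curve $E_i$. If $\mu$ and $\mu'$ are the commuting local meridians of $D_i$ and $D_{i+1}$ at $P_i$, then the meridians
of the two exceptional curves are $\mu\mu'$ and $\mu\mu'^2$. Give multiplicity $1$ to the $E_i$ and multiplicity $3$ to all other
components of the total transform of $D$. Let $Y_0$ be the surface provided by Lemma~\ref{l:orb}, and $L_0$ the pullback of
$\mathcal O(E_1)$.

The canonical section trivialises $\mathcal O(E_1)$ over $X\setminus D$. Therefore $\pi(Y_0,L_0)$ is the quotient of
$\pi_1(X\setminus D)\times\langle z\mid z^3\rangle$ by the cubes of the meridians of $D$ and by the relations
\begin{equation}\label{e:vertex}
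\mu\mu'^{-1}=z^{\epsilon_i}\quad\text{at }P_i \ ,\qquad\text{where }\epsilon_1=1\text{ and }\epsilon_2=\dots=\epsilon_5=0 \ .
\end{equation}
The group $\pi(Y_0^\sigma,L_0^\sigma)$ has the same description in terms of $X^\sigma$, $D^\sigma$ and the $P_i^\sigma$.

{\it The element $z$ dies for $(Y_0,L_0)$.} The interior of $\Omega$ is disjoint from $D$, and its open sides consist of smooth
points of $D$. Take the base point in the interior, and let $\mu_i$ be the meridian of $D_i$ reached by a path in $\Omega$ to the
$i$th side. Then $\mu_i$ and $\mu_{i+1}$ are the local meridians at $P_i$, reached by a common path in $\Omega$. So
$\mu_i\mu_{i+1}^{-1}=z^{\epsilon_i}$ for all $i$, and the product of these five equations is $1=z$.

{\it The element $z$ survives for $(Y_0^\sigma,L_0^\sigma)$.} The preimage $\tilde D$ of $D^\sigma$ in the universal covering
$\Ball$ of $X^\sigma$ is a locally finite union of complex geodesics. Form a graph whose vertices are these complex geodesics, with
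one edge for each point over one of the $P_i^\sigma$, joining the two complex geodesics through that point. A cycle in this graph
would give a closed right-angled geodesic polygon, whose sides are longer than $d$ by (b) and~\eqref{e:far}. So the graph is a
forest. Hence there is a $\Z/3$-valued function $h$ on its vertices such that $h(G)-h(G')=\epsilon_i$ whenever $G$ and $G'$ lie
over $D_i^\sigma$ and $D_{i+1}^\sigma$ and meet in a point over $P_i^\sigma$. Define a homomorphism
$$
\pi_1(\Ball\setminus\tilde D)\times\langle z\mid z^3\rangle\longrightarrow\Z/3 \ ,\qquad
(\alpha,z^k)\longmapsto k+\sum_G h(G)\operatorname{lk}(\alpha,G) \ .
$$
The sum of linking numbers is finite, because a disc spanning $\alpha$ meets only finitely many $G$. The domain is a normal
subgroup of $\pi_1(X^\sigma\setminus D^\sigma)\times\langle z\mid z^3\rangle$ containing all conjugates of the relators. The
homomorphism kills each of these conjugates, by the choice of $h$, and it does not kill $z$. Thus $z$ survives.

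Note that $\pi_1(Y_0^\sigma)$ surjects onto the lattice $\pi_1(X^\sigma)$, and so contains a nonabelian free group. If
$b_1(Y_0)=0$ we are done. Otherwise let $Y_0\to A$ be the Albanese map, with $\dim A=q>0$, put $k=2q+2$, and let
$f\colon Y_0^k\to A$ be the sum of the Albanese maps of the factors. At a critical point of $f$ some nonzero holomorphic one-form
vanishes at all $k$ coordinates. So the critical locus has dimension at most $q-1+k$, and codimension at least $q+3$. Thus
Lemma~\ref{l:alb} applies to a smooth fibre $F$, and also to $F^\sigma$.

Write $\pi=\pi_1(Y_0)$. Then $\pi_1(F)$ is the kernel of $\pi^k\to\pi_1(A)$. Its commutator subgroup is all of $[\pi,\pi]^k$,
because
$$
[(g,g^{-1},1,\dots),(g',1,g'^{-1},\dots)]=([g,g'],1,1,\dots) \ .
$$
Hence $H_1(F;\Q)$ is the kernel of the sum map $H_1(Y_0;\Q)^k\to H_1(Y_0;\Q)$. The symmetric group $\mathfrak S_k$ acts on $F$, and
has no invariants in this kernel. By Serre's construction, cf.~\cite[Ch.~1]{ABCKT}, there is a simply connected smooth projective
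variety $Q$ with a free action of $\mathfrak S_k$. Then $Y_1=(F\times Q)/\mathfrak S_k$ has $b_1(Y_1)=0$, and the exterior tensor
power $L_0^{\boxtimes k}$ induces a line bundle $L_1$ on $Y_1$.

Since $\pi_2(F)\to\pi_2(Y_0^k)$ is surjective, $c_1(L_1)$ is nonzero modulo $3$ on $\pi_2(Y_1)$. On the other hand, $c_1(L_1^\sigma)$
vanishes modulo $3$ on $\pi_2(Y_1^\sigma)$, because on $F^\sigma\times Q^\sigma$ it is a sum of pullbacks of $c_1(L_0^\sigma)$.
Finally, the subgroup $\pi_1(F^\sigma)$ of $\pi_1(Y_1^\sigma)$ surjects onto $\pi_1(Y_0^\sigma)$. By the Lefschetz theorem, a general
two-dimensional linear section $Y\subset Y_1$, with $L=L_1|_Y$, has all the required properties.
\end{proof}

\subsection{A quotient of a braid group}

In this subsection $L$ is any line bundle on a smooth projective surface $Y$ with $b_1(Y)=0$. Choose a Lefschetz pencil of curves
$C_t\subset Y$ of genus at least $2$, with singular members over $t_1,\dots,t_r$, and put $T=\PP^1\setminus\{t_1,\dots,t_r\}$. Let
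$C$ be the curve over a base point, $\varphi_1,\dots,\varphi_r$ standard generators of $\pi_1(T)$, and
$\gamma_1,\dots,\gamma_r\subset C$ the corresponding vanishing cycles. Their homology classes span $H_1(C;\Q)$ and are conjugate up
to sign under the monodromy. In particular, none of the $\gamma_j$ separates $C$.

Fix $n\geq 7$ with $n+\deg(L|_C)\equiv 0\pmod 3$. Let $\cB_0$ be the variety of pairs $(t,u)$, where $t\in T$ and $u\subset C_t$ is
a set of $n$ distinct points. Let
$$
\cB=\{(t,u,M)\mid (t,u)\in\cB_0,\ M\in\Pic(C_t),\ M^{\otimes 3}\cong L|_{C_t}(u)\} \ .
$$
This is a finite unramified covering of $\cB_0$. Fix a base point in $\cB$, with underlying configuration $u\subset C$. The group
$\Pi=\pi_1(\cB_0)$ is an extension of $\pi_1(T)$ by the $n$-strand braid group $\Br$ of $C$. By the Birman exact sequence it is the
fibre product
$$
\Pi=\pi_1(T)\times_{\Mod(C)}\Mod(C,u) \ .
$$

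A vector in $L^\times$ over $C\setminus u$ has three cube roots in $M$. In this way the possible bundles $M$ correspond to the
homomorphisms
$$
\xi\colon\pi_1(L^\times|_{C\setminus u})\longrightarrow\Z/3
$$
that take the value $1$ on $z$, and on the small positive loop around each point of $u$, lifted by a local trivialisation of $L$.
These $\xi$ form a torsor under $H^1(C;\Z/3)$. The braid group acts on it by translations, through the surjection
$\Br\to H_1(C;\Z)$ that adds up the strands, and Poincar\'e duality. So $\cB$ is connected, its fundamental group is the stabiliser
$\Pi_\xi$ of the homomorphism $\xi$ given by the base point, and $\Pi=\Pi_\xi\cdot\Br$.

We call a simple closed curve $\gamma\subset C\setminus u$ {\it special} if it is of one of the following two kinds, and we attach
to it an element $\tau_\gamma\in\Pi$. Here $T_\gamma$ denotes the Dehn twist.
\begin{itemize}
\item[(I)] $\gamma$ bounds a disc in $C$ containing $k\geq 2$ points of $u$. Then $\tau_\gamma=(1,T_\gamma)\in\Br$.
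\item[(II)] $\gamma$ is isotopic in $C$ to $\gamma_j$, for a specified $j$. Then $\tau_\gamma=(\varphi_j,T_\gamma)$.
\end{itemize}
For fixed $k$, or fixed $j$, these elements form a single orbit under conjugation by $\Br$. In case (II) this uses that
$C\setminus\gamma$ is connected.

A special curve bounds a disc in $Y$, which in case (II) consists of the isotopy and the Lefschetz thimble. Trivialising $L$ over
this disc gives a lift $\hat\gamma$ to $L^\times$. It does not depend on the isotopy, since every map from a torus to $C$ has degree
zero. We call $w(\gamma)=\xi(\hat\gamma)\in\Z/3$ the {\it weight} of the oriented curve $\gamma$. In case (I) it is $\pm k$. If
$\gamma$ is pushed to one side across $k$ points of $u$, its weight changes by $\pm k$, with a sign depending only on the side. The
element $\tau_\gamma$ changes $\xi$ by $\pm w(\gamma)$ times the Poincar\'e dual of $[\gamma]$. So it lies in $\Pi_\xi$ unless
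$\gamma$ is of kind (II) and of nonzero weight, in which case its cube does.

Let $K$ be the normal subgroup of $\Pi_\xi$ generated by the elements
\begin{equation}\label{e:rel}
\begin{array}{ll}
s^3 & \text{for all half twists } s\in\Br \ ,\\
\tau_\gamma^2 & \text{for all special $\gamma$ with } w(\gamma)=0 \ ,\\
\tau_\gamma^3 & \text{for all special $\gamma$ with } w(\gamma)\neq 0 \ ,
\end{array}
\end{equation}
and put $\Gamma=\Pi_\xi/K$. We will show that $\Gamma$ is finite if $z$ dies, and has $\pi_1(Y)$ as a subquotient if $z$ survives.
Both arguments use a homomorphism $\eta$, which we now define.

Arrange the points of $u$ in a row inside a disc in $C$, number them $1,\dots,n$, and let $s_1,\dots,s_{n-1}$ be the standard half
twists. Let $A'$ and $A$ be disjoint round discs around the points $1,2$ and $3,4$ respectively. Let $U\supset A'\cup A$ be a round
disc containing no further point of $u$, and $p\subset U$ the straight segment from a point $b\in\partial A'$ to $\partial A$. Put
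$$
C'=C\setminus\operatorname{int}A' \ ,\qquad E=\pi(C',L) \ .
$$
For a loop $\alpha$ in $C'\setminus u$ based at $b$, choose a lift $\tilde\alpha$ to a based loop in $L^\times$, and set
$$
\chi(\alpha)=[\tilde\alpha]\,z^{-\xi(\tilde\alpha)}\in E \ .
$$
This is independent of the lift and defines a homomorphism $\chi\colon\pi_1(C'\setminus u,b)\to E$. If $\alpha$ is null-homotopic in
$C'$ and encloses $k$ points of $u$, counted with multiplicity, then $\chi(\alpha)=z^{-k}$.

Let $\Theta$ be the fundamental group of the space of configurations in $C'$ consisting of a parametrised disc, initially $A$, and
$n-4$ unordered points outside it. Its elements are mapping classes of $(C,u)$ that fix $A'$ and $A$ pointwise, and that are isotopic
to the identity relative to $A'$ once $A$ and the other points are forgotten. There is a natural homomorphism $\Theta\to\Br$. Let
$\Theta_\xi$ and $\Theta_K$ be the preimages of $\Pi_\xi$ and $K$. An element $\theta\in\Theta_\xi$ preserves $\xi$ and acts trivially
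on $E$, so that $\chi\circ\theta_*=\chi$. It follows that
$$
\eta\colon\Theta_\xi\longrightarrow E \ ,\qquad\eta(\theta)=\chi\bigl(p\cdot\theta(p)^{-1}\bigr)
$$
is a homomorphism. It also follows that replacing $p$ by another path in $C'\setminus u$ with the same endpoints changes $\eta$ only
by a conjugation.

The homomorphism $\eta$ is surjective. Indeed, the image of $\eta(\theta)$ in $\pi_1(C')$ is, up to inversion, the loop along which
$A$ travels. Every loop occurs, because the change in $\xi$ can be corrected by moving the fifth point. Moreover, the twist $T_A$
along $\partial A$, which maps to $s_3^2\in\Br$, has $\eta(T_A)=z^{\pm 2}$.

\begin{lem}\label{l:ker}
The subgroup $\eta(\Theta_K)$ contains the kernel of the natural map $E\to\pi(Y,L)$.
\end{lem}
\begin{proof}
Blowing up the base points of the pencil does not change $\pi_1(L^\times)$. Neither does the subsequent removal of a smooth fibre,
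because its meridian bounds a disc in an exceptional curve, on which $L$ is trivial. What remains of the blowup retracts onto the
union of $C$ and the thimbles. Therefore $E\to\pi(Y,L)$ is surjective, and its kernel is normally generated by the lifts
$\hat\gamma_0$, where $\gamma_0$ is $\partial A'$ or a curve in $C'$ isotopic in $C$ to some $\gamma_j$. Since $\eta$ is surjective,
$\eta(\Theta_K)$ is normal in $E$. So it suffices to show that it contains conjugates of both $\hat\gamma_0^3$ and $\hat\gamma_0^2$.

Choose an annulus in the interior of $C'$ whose core is isotopic in $C'$ to $\gamma_0$, and which contains $A$ and the points
$5,6,7$ but no other point of $u$. In it we can find disjoint curves $\gamma$ and $\gamma'$, parallel to the core and avoiding
$A\cup u$, in each of the following two positions.
\begin{itemize}
\item[(i)] The region between them contains $A$ and no further point of $u$, and both weights are nonzero. In this case put $m=3$.
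\item[(ii)] The region between them contains $A$ and exactly one further point, and both weights are zero. In this case put $m=2$.
\end{itemize}
Indeed, the two weights differ by $\pm2$ in (i) and are equal in (ii). The weight of $\gamma$ can be prescribed arbitrarily, by
placing zero, one or two of the remaining points on the side of $\gamma$ away from $A$.

The element $\theta=T_\gamma^mT_{\gamma'}^{-m}$ of $\Theta$ maps to $\tau_\gamma^m\tau_{\gamma'}^{-m}\in K$. We compute $\eta(\theta)$
with a path from $b$ to $\partial A$ that crosses $\gamma\cup\gamma'$ exactly once, say in $\gamma$. This shows that $\eta(\theta)$ is
conjugate to $(\hat\gamma z^{-w(\gamma)})^{\pm m}$. In both cases $m\cdot w(\gamma)=0$, so $\eta(\theta)$ is conjugate to
$\hat\gamma_0^{\pm m}$.
\end{proof}

\begin{prop}\label{p:dies}
If $z$ dies for $(Y,L)$, then $\Gamma$ is finite.
\end{prop}
\begin{proof}
Let $K_0\subset K$ be generated by those elements~\eqref{e:rel} that come from half twists and from curves of kind (I). It is normal in
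$\Br$, and we begin with a calculation in $\Br/K_0$.

Let $\delta$ be the positive half turn of the points $1,\dots,4$ in $U$. Let $y$ be the full twist of the points $3,4,5$, and $\tau$
the full twist of the points $1,\dots,5$. In the braid group of the disc we have
\begin{equation}\label{e:braid}
(\delta y)^2=\tau s_1^2s_3^2 \ .
\end{equation}
To see this, write $\delta=\beta s_1s_3$ and $y=\alpha s_3^2$. Here $\beta=s_2s_1s_3s_2$ interchanges the discs $A'$ and $A$ without
rotating them, and $\alpha=s_4s_3^2s_4$ moves the fifth point around $A$. The full twist on three strands is $(s_1s_2^2)^2$. Doubling
the first two strands in this identity gives $(\beta\alpha)^2=\tau s_1^{-2}s_3^{-2}$. Since $s_1$ and $s_3$ commute with $\alpha$ and
are interchanged by conjugation with $\beta$, we get $(\delta y)^2=(\beta\alpha)^2s_1^4s_3^4$, which is~\eqref{e:braid}.

The right hand side $c$ of~\eqref{e:braid} commutes with $\delta$. Modulo $K_0$ we have $y^2=1$, $\delta^6=1$ and $c^3=1$, by the
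relations for discs containing three, four and five points and for half twists. Hence $y\delta y^{-1}=\delta^{-1}c$. Cubing this
shows that
$$
x=\delta^3
$$
commutes with $y$ modulo $K_0$. Note also that $xs_3x^{-1}=s_1$.

Let $\Theta_0\subset\Theta$ be the subgroup of motions in which $A$ travels along a null-homotopic loop in $C'$. It is generated by the
central element $T_A$ and the braid group of $n-4$ points in $C'\setminus A$. By the standard generators for surface braid
groups~\cite{Bel}, it is therefore generated by $T_A$, by $y$, and by braids supported in $C\setminus U$. For $\theta\in\Theta_0$ let
$\kappa(\theta)\in\Z$ be the number of points of $u$ enclosed by the null-homotopic loop $p\cdot\theta(p)^{-1}$. Then $\kappa$ is a
homomorphism with $\kappa(T_A)=\pm2$ and $\kappa(y)=\pm3$, and it vanishes on braids supported in $C\setminus U$. All these generators
except $T_A$ commute with $x$ modulo $K_0$. Consequently, for every $\theta\in\Theta_0$ there is an integer $j$ such that
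\begin{equation}\label{e:conj}
\theta x\theta^{-1}=s_3^{2j}xs_3^{-2j}\ \text{ in }\Br/K_0 \ ,\qquad\kappa(\theta)\equiv\pm 2j\pmod 3 \ .
\end{equation}

Now assume that $z$ dies. By Lemma~\ref{l:ker} there is a $\theta\in\Theta_K$ with $\eta(\theta)=z$. Then $\theta\in\Theta_0$ and
$z=z^{-\kappa(\theta)}$ in $E$. As $C'$ is aspherical, $z$ has order $3$ in $E$, so the integer $j$ in~\eqref{e:conj} is prime to $3$.
In $\Gamma$ the element $\theta$ is trivial and $s_3^3=1$. Thus $x$ commutes with $s_3$, and so $s_1=s_3$ in $\Gamma$.

The disc in which we arranged the points was arbitrary. Hence $K$ contains all $\Br$-conjugates of $s_1s_3^{-1}$. Modulo these
conjugates any two half twists along disjoint arcs are equal, so all the $s_i$ are equal. Their common value $s$ is central, because
$\Br$ is generated by the $s_i$ and by motions of the last point that avoid $A'$. The quotient of $\Br$ by all half twists is
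$H_1(C;\Z)$. The elements constructed in case (i) of the proof of Lemma~\ref{l:ker} lie in $K$ and have the classes $\pm6[\gamma_j]$,
which span a subgroup of finite index in $H_1(C;\Z)$. Since also $s^3=1$, we conclude that $K\cap\Br$ has finite index in $\Br$.

Finally, for each $j$ there are special curves of kind (II) of zero and of nonzero weight. So the image of $K$ in $\pi_1(T)$ contains
$\varphi_j^2$ and $\varphi_j^3$, and is the whole group. Therefore $K$ has finite index in $\Pi$.
\end{proof}

\begin{prop}\label{p:survives}
If $z$ survives for $(Y,L)$, then there is a homomorphism $\rho$ from $\pi_1(\cB)=\Pi_\xi$ to some group such that:
\begin{enumerate}
\item $\rho$ is trivial on $K$;
\item $\rho(\mu)$ has finite order for every meridian $\mu$ of a boundary divisor in a smooth compactification of $\cB$;
\item the subgroup $\rho(\Theta_\xi)$ surjects onto $\pi_1(Y)$.
\end{enumerate}
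\end{prop}
\begin{proof}
Let $\omega$ be a generator of $\F_4^\times$, and put $V=\F_4[\pi(Y,L)]/(z-\omega^{-1})$. Since $z$ survives, this is a faithful
$\pi(Y,L)$-module. We regard it as a local system on $L^\times$. Over $C\setminus u$, its tensor product with the rank one system
$\omega^\xi$ has trivial monodromy along the fibres of $L^\times$. So it descends to a local system $\V$ on $C\setminus u$. The
monodromy of $\V$ along a special curve $\gamma$ is the scalar $\omega^{w(\gamma)}$, and on $C'\setminus u$ it is given by $\chi$. Put
$W=H_1(C\setminus u;\V)$.

A loop in $\cB$ gives an isotopy of the pointed curve $(C,u)$ inside $Y$, which we lift to $L^\times$. The local system $V$ is
transported canonically, because it is defined on all of $L^\times$. The system $\omega^\xi$ is carried to an isomorphic one, and the
isomorphism is unique up to $\F_4^\times$. We obtain an automorphism of the pair $(C\setminus u,\V)$ up to isotopy and scalars, and
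hence a homomorphism
$$
\rho\colon\Pi_\xi\longrightarrow\PGL(W) \ .
$$

Suppose that an automorphism $g$ of this pair is the identity outside a union $R$ of disjoint annuli. Then $g_*-1$ factors as
$$
W\longrightarrow H_1(R,\partial R;\V)\longrightarrow H_1(R;\V)\longrightarrow W \ .
$$
The natural map $H_1(R;\V)\to H_1(R,\partial R;\V)$ vanishes, so $(g_*-1)^2=0$. In characteristic $2$ this means $g_*^2=1$. If $R$ is
a single annulus along which the monodromy is $\omega^{\pm1}$, then $H_*(R;\V)=0$, and so $g_*=1$.

We apply this to prove (1). For $\gamma$ of kind (I), the element $\tau_\gamma$ acts on $\V$ by the identity on the outer side of an
annulus around $\gamma$, and by $\omega^{\pm w(\gamma)}$ on the inner side. For $\gamma$ of kind (II), we may move the base point so
that $\tau_\gamma$ is a small loop around $t_j$, with $u$ away from the node. Away from the node the family of curves in $Y$ is trivial
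over a disc around $t_j$. So any power of $\tau_\gamma$ that lies in $\Pi_\xi$ acts by a scalar on the connected complement of an
annulus around $\gamma$, and we normalise this scalar to be $1$. For both kinds, then, $\tau_\gamma$ is supported in the annulus if
$w(\gamma)=0$, and $\tau_\gamma^3$ is if $w(\gamma)\neq0$. By the previous paragraph $\rho(\tau_\gamma^2)=1$ in the first case, and
$\rho(\tau_\gamma^3)=1$ in the second.

The boundary of a disc containing exactly two points of $u$ has vanishing homology with coefficients in $\V$. So $W$ is the direct sum
of the first homology of the inside, which is isomorphic to $V$, and that of the outside. The half twist in this disc acts by a scalar
in $\F_4^\times$ on the first summand and trivially on the second. Its cube therefore acts trivially. This proves (1).

For (2), take a small punctured disc in $\cB$ representing $\mu$. By semistable reduction, after a base change of some degree $k$ the
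family of pointed curves extends over the centre, together with its map to $Y$. The central fibre is reduced and nodal, and the marked
points are distinct smooth points of it. As before, $\mu^k$ acts by a scalar on each component of the complement of the vanishing
annuli. Hence $\mu^{3k}$ is supported in these annuli, and $\rho(\mu)^{6k}=1$.

For (3), let $\theta\in\Theta_\xi$, and normalise its action on $\V$ to be the identity over $A'$. If we identify the fibres at the two
ends of $p$ by parallel transport, then $\theta$ acts over $A$ as $\eta(\theta)^{\pm1}$ acts on $V$. Thus it preserves the direct
summands $H_1(A'\setminus u;\V)\cong V$ and $H_1(A\setminus u;\V)\cong V$ of $W$, acting trivially on the first and through
$\eta(\theta)^{\pm1}$ on the second. If $\rho(\theta)=1$, it follows that $\eta(\theta)$ is trivial in $\pi(Y,L)$. So the surjection
$\Theta_\xi\to E\to\pi_1(Y)$ factors through $\rho(\Theta_\xi)$.
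\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{t:amp}]
Construct $\cB\to\cB_0$ from $(Y,L)$ as above. The construction is algebraic, so $\cB^\sigma\to\cB_0^\sigma$ is obtained in the same way
from $(Y^\sigma,L^\sigma)$ and the conjugate pencil. We have to describe the relations~\eqref{e:rel} algebraically as well.

Consider the following divisors at infinity of $\cB_0$, that is, prime divisors on a suitable smooth compactification. For
$2\leq k\leq n$ let $G_k$ be the divisor along which $k$ points collide. It is obtained by blowing up a partial diagonal in the $n$th
fibre power of the family of curves and dividing by the symmetric group. Its meridian is a half twist if $k=2$, and the full twist of
$k$ points if $k\geq3$. For $1\leq j\leq r$ let $F_j$ be the divisor $t=t_j$, whose general point is a set of $n$ distinct smooth points
of the irreducible curve $C_{t_j}$. Its meridian is an element $\tau_\gamma$ of kind (II).

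Choose a smooth projective compactification of $\cB$, with simple normal crossings boundary, on which all the finitely many divisors
lying over the $G_k$ and the $F_j$ appear. We assign multiplicities to them as follows:
\begin{itemize}
\item a divisor over $G_k$ has multiplicity $2$ if $3$ divides $k$, and $3$ otherwise;
\item a divisor over $F_j$ has multiplicity $2$ if $\cB\to\cB_0$ is unramified along it, and $1$ otherwise.
\end{itemize}
These rules are preserved by $\sigma$. If a divisor at infinity of $\cB_0$ has meridian $\mu$, then the meridians of the divisors over it
are the elements $(g\mu g^{-1})^e$. Here $g\in\Pi$, and the ramification index $e$ is the smallest positive exponent for which this
element lies in $\Pi_\xi$. Up to conjugation in $\Pi_\xi$ we may take $g\in\Br$. Thus $e=1$, except for curves of kind (II) and nonzero
weight, where $e=3$. It follows that the meridians raised to the assigned multiplicities normally generate exactly $K$. The same holds
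for $\cB^\sigma$.

Let $\rho$ be the homomorphism on $\pi_1(\cB^\sigma)$ given by Proposition~\ref{p:survives}. To each remaining boundary component $D$ we
assign as its multiplicity the order of the image under $\rho$ of a meridian of $D^\sigma$, which is finite by part (2). Let $S$ be the
surface given by Lemma~\ref{l:orb}. Then $\pi_1(S)$ is a quotient of the group $\Gamma$ of $(Y,L)$, and so is finite by
Proposition~\ref{p:dies}. On the other hand, $\rho$ factors through $\pi_1(S^\sigma)$, by part (1) and the choice of multiplicities. By
part (3), a subgroup of $\pi_1(S^\sigma)$ surjects onto $\pi_1(Y^\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Extend $\sigma$ to an automorphism of $\C$. Theorems~\ref{t:z} and~\ref{t:amp} give a smooth projective surface with finite fundamental
group, such that the fundamental group of its conjugate contains a nonabelian free group. Let $S$ be its universal covering. Then
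$S^\sigma$ is a connected finite covering of the conjugate surface, so $\pi_1(S^\sigma)$ still contains a nonabelian free group.

It remains to descend to $\Qbar$. The surface $S$ is a fibre of a smooth projective family over an irreducible variety, both defined
over $\Qbar$, and $S^\sigma$ is a fibre of the conjugate family. In each of these two families all complex fibres are diffeomorphic. So
we may replace $S$ by the fibre over any $\Qbar$-point.
\end{proof}

\section{Discussion}

\subsection{A proof without Theorem~\ref{t:GJ}}

The faithfulness of the Galois action enters only in the last line of the proof of Lemma~\ref{l:far}. If $\sigma(\sqrt5)=-\sqrt5$, one
can conclude directly. The class of $x$ acts on the tangent space at $a_N$ by $e^{2\pi i/5}$, and hence on the tangent space at
$a_N^\sigma$ by $\sigma(e^{2\pi i/5})=e^{\pm4\pi i/5}$. So $\phi$ sends a rotation by $2\pi/5$ to a rotation by $\pm4\pi/5$, and cannot
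be induced by an isometry. Thus the failure of Galois invariance for simple connectivity rests only on classical results.

\subsection{The hypotheses of Theorem~\ref{t:main}}

Neither the condition on $\sigma$ nor the dimension can be improved. If an automorphism of $\C$ restricts to the identity or to complex
conjugation on $\Qbar$, then the specialisation argument above shows that every smooth projective variety is diffeomorphic to its
conjugate. Conjugate curves are always diffeomorphic. In the other direction, taking products with projective spaces gives examples as
in Theorem~\ref{t:main} in every dimension at least two.

\subsection{K\"ahler groups without finite quotients}

The groups $\pi_1(S^\sigma)$ in Theorem~\ref{t:main} have no nontrivial finite quotients. By Malcev's theorem they have no nontrivial
finite-dimensional linear representations over any field. This explains why the space $W$ in Proposition~\ref{p:survives} has to be
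infinite-dimensional. We have only bounded these groups from below, and we do not know the kernel of $\rho$. It would be interesting to
identify them, and to decide whether a construction of this kind can produce an infinite simple K\"ahler group.

\end{document}
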